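\documentclass[a4paper,USenglish]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\sol}{\operatorname{sol}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\subw}{\operatorname{subw}}
\newcommand{\adw}{\operatorname{adw}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{Submodular width is almost, but not exactly,\\ the exponent of compiling constraint networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The solutions of a constraint satisfaction instance, or the answers to a join query, can often be stored compactly as a circuit in decomposable negation normal form (DNNF). If the constraints form a hypergraph $H$ and contain at most $N$ tuples each, then size $N^{O(k)}$ suffices, where $k$ is the \emph{submodular width} of $H$. For bounded arity this is optimal. For unbounded arity the known lower bound is only $N^{\Omega(k^{1/4})}$, and it has been open whether the true exponent is linear in $k$.

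We show that it is not. For every $\varepsilon>0$ there is a hypergraph whose instances can all be compiled, and hence solved and counted, in time $O(N^{\varepsilon k})$. The main step is to amplify the Zhang--Yeung inequality until polymatroids and entropy functions differ by an arbitrarily large factor.

We also show that the saving can only be small: every hypergraph has instances that require DNNFs of size $N^{\Omega(k/\sqrt{\log k})}$. Along the way we prove that submodular width is $O(a\sqrt{\log a})$, where $a$ is the adaptive width, and that this bound is optimal. The previous bound was $O(a^4)$.
\end{abstract}

\tableofcontents

\section{Introduction}

In \emph{knowledge compilation}, the solutions of a problem are translated once into a data structure on which later tasks are easy. A standard target are circuits in \emph{decomposable negation normal form} (DNNF)~\cite{Darwiche01}, known in database theory as factorised representations~\cite{OZ15}. They support satisfiability testing and enumeration and, if they are deterministic, also counting. It is therefore important to know which systems of constraints have small DNNFs.

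Berkholz, Mengel and Wilhelm~\cite{BMW24} determined this for restrictions on the \emph{type} of the constraints. Their classification rests on two observations. A relation may be easy because it splits into blocks that each decompose, even if every block needs a different partition of the variables. And if every balanced partition cuts many constraints that do not decompose, then all rectangles are small and all DNNFs are large.

The picture is less complete when the relations are arbitrary and the \emph{hypergraph} $H$ of the constraints is fixed. Let $N$ bound the number of tuples per relation. For bounded arity, Berkholz and Vinall-Smeeth~\cite{BV26} proved that the worst-case DNNF size is $N^{\Theta(\mathrm{tw}(H))}$. For unbounded arity, treewidth is replaced by Marx's submodular width $\subw(H)$~\cite{Marx13}, and size $N^{O(\subw(H))}$ is always achievable~\cite{Marx13,BS19,BV26}. Here the lower bound of~\cite{BV26} is $N^{\Omega(\subw(H)^{1/4})}$. This leaves the question of whether submodular width gives the right exponent up to a constant factor, as treewidth does.

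We answer this question negatively. We construct hypergraphs for which DNNFs can be computed in time $N^{o(\subw(H))}$. As in~\cite{BMW24}, the algorithm splits relations into blocks and lets the decomposition depend on the blocks. It is faster than submodular width predicts because the blocks obey information inequalities that do not follow from submodularity.

We then use rectangles to show that the exponent is always at least of order $\subw(H)/\sqrt{\log\subw(H)}$. The same argument determines, up to a constant factor, how much larger submodular width can be than adaptive width. None of our results depends on a complexity assumption.

\subparagraph*{Further related work.}
Marx~\cite{Marx13} proved that $\subw(H)=O(\adw(H)^4)$ for the adaptive width $\adw(H)$. The fourth root also appears in his conditional lower bound for deciding satisfiability. We use his theorem on highly connected sets, and his idea of splitting a relation into almost uniform parts. The PANDA algorithm~\cite{ANS17} evaluates queries with exponent $\subw(H)$. Fast matrix multiplication can lower this exponent for Boolean queries~\cite{AHS25}, whereas our algorithm is combinatorial and produces a circuit.

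Closest to our upper bound are two papers. Abo Khamis, Ngo and Suciu~\cite{ANS17} used the Zhang--Yeung inequality~\cite{ZY98} to show that size bounds based on polymatroids are not tight. Taking disjoint copies of their example increases the difference between the two exponents, but not their ratio. Fan, Koutris and Zhao~\cite{FKZ24} showed that the size of semiring circuits for a query is governed by an entropic variant of submodular width. To our knowledge, no unbounded ratio was known in either setting.

Amplifying a small gap between information inequalities by a product is an idea of Blasiak, Kleinberg and Lubetzky~\cite{BKL11}. In our setting the difficulty is to produce a polymatroid on the product. We do so with a predimension function in the style of Hrushovski~\cite{Hrushovski93}, truncated on a sparse graph as in the matroids of Balcan and Harvey~\cite{BH18}.

For the lower bound we apply the structure theorem of Arora, Rao and Vazirani~\cite{ARV09} to vertex separators, as Feige, Hajiaghayi and Lee~\cite{FHL08} did for graphs. Balanced separators in hypergraphs were rounded with logarithmic losses in~\cite{KLSSX24}. The last step, from separators to DNNFs, follows~\cite{BCMS16,BMW24,BV26}.

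\subparagraph*{Outline of the paper.}
Section~\ref{sct:prelim} fixes notation. Section~\ref{sct:gadgets} introduces gadgets with ports and states the main theorems. In Section~\ref{sct:properties} we construct the gadgets that we need and bound the width of the resulting hypergraphs. The algorithm follows in Section~\ref{sct:algorithms} and the lower bounds in Section~\ref{sct:lower}. Section~\ref{sct:modular} treats adaptive width, and Section~\ref{sct:conclusion} lists open questions.

\section{Preliminaries}\label{sct:prelim}

\subparagraph*{Hypergraphs and instances.}
Hypergraphs $H=(V,E(H))$ are finite and non-empty, and every vertex lies in an edge. Two vertices are \emph{adjacent} if some edge contains both. Paths, induced paths and components refer to this adjacency relation. An \emph{$H$-instance} $I$ consists of a finite domain $D$ and a relation $R_e\subseteq D^e$ for every edge $e$. Its solution set $\sol(I)$ contains the maps $V\to D$ whose restriction to every $e$ lies in $R_e$. The instance is \emph{$N$-bounded}, for $N\ge2$, if $|R_e|\le N$ for all $e$. We write $\pi_X$ for the projection to $X$. In bounds that involve $N$, the hypergraph is fixed and hidden constants may depend on it. Logarithms have base $2$.

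\subparagraph*{Polymatroids.}
A \emph{polymatroid} on a finite set $U$ is a monotone function $g\colon 2^U\to\mathbb R$ with $g(\emptyset)=0$ that is \emph{submodular}, i.\,e., $g(A\cup B)+g(A\cap B)\le g(A)+g(B)$. It is \emph{entropic} if there are finite random variables $(X_u)_{u\in U}$ such that $g(A)$ is the Shannon entropy of $(X_u)_{u\in A}$. If $h$ is entropic on $U$ and we fix a set $u^*\subseteq U$ for every element $u$ of another finite set, then $A\mapsto h(\bigcup_{u\in A}u^*)$ is entropic as well.

\subparagraph*{Width measures.}
A \emph{tree decomposition} of $H$ is a tree whose nodes carry sets of vertices, called bags. Every edge must be contained in a bag, and the bags containing any given vertex must form a subtree. For a polymatroid $b$ on $V$, the \emph{$b$-width} of $H$ is the minimum over all tree decompositions of the largest value of $b$ on a bag. We call $b$ \emph{edge-dominated} if $b(e)\le1$ for all edges $e$. The \emph{submodular width} $\subw(H)$ is the largest $b$-width for an edge-dominated polymatroid $b$.

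A \emph{fractional independent set} is a map $\mu\colon V\to[0,1]$ for which $\mu(A):=\sum_{v\in A}\mu(v)$ is edge-dominated. The \emph{adaptive width} $\adw(H)$ is the largest $\mu$-width for such a map. Clearly, $1\le\adw(H)\le\subw(H)$.

\subparagraph*{DNNF.}
A DNNF is a circuit in which every gate $t$ has a variable set $\var(t)$ and computes a set of assignments to it. An input gate computes a single assignment $v\mapsto a$. A $\times$-gate has two children with disjoint variable sets and computes their product. A $\cup$-gate has children with equal variable sets and computes their union. The DNNF is \emph{deterministic} if all unions are disjoint. It is a DNNF \emph{for $I$} if its output gate computes $\sol(I)$. Its size is the number of gates and wires. The following fact is standard.

\begin{lemma}[\cite{OZ15}]\label{lem:dp}
Given a tree decomposition of $H$ and a relation with at most $M$ tuples on every bag, a deterministic DNNF for the assignments satisfying all these relations can be computed in time $M(\log M)^{O(1)}$.
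\end{lemma}

A \emph{rectangle} with respect to a partition $(X,Y)$ of $V$ is a set $\mathfrak R$ of assignments with $\mathfrak R=\pi_X\mathfrak R\times\pi_Y\mathfrak R$. We need a weighted version of the rectangle covers from~\cite{BCMS16,BMW24}.

\begin{lemma}\label{lem:rectangles}
Let $m$ be a probability measure on $V$ with $m(v)\le2/3$ for all $v$. If $I$ has a DNNF of size $s$, then $\sol(I)$ is a union of at most $s$ rectangles, each with respect to some partition $(X,Y)$ with $m(X),m(Y)\le2/3$.
\end{lemma}
\begin{proof}
Every solution is produced by a proof tree, which starts at the output and keeps both children of a $\times$-gate and one child of a $\cup$-gate. For a gate $t$, the solutions with a proof tree through $t$ form a rectangle with respect to $(\var(t),V\setminus\var(t))$, because the parts below $t$ can be exchanged. Walk down a proof tree, taking at each $\times$-gate a child whose variable set has the larger measure. The first gate $t$ with $m(\var(t))\le2/3$ satisfies $m(\var(t))>1/3$. So the rectangles of such gates cover $\sol(I)$.
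\end{proof}

\section{Gadgets with ports}\label{sct:gadgets}

Submodular width measures a bag by an arbitrary edge-dominated polymatroid. Suppose, however, that an algorithm can afford to list all solutions of a small part of the instance. Then it sees an actual distribution on this part, and hence an entropic polymatroid. We look for small parts whose connections to the outside appear large to some polymatroid, but small on average to all entropic ones.

\begin{definition}[Gadget]
A \emph{gadget} $K$ consists of a set $U$ with $|U|\ge2$, a non-empty family $\cE$ of subsets of $U$, and non-empty sets $P_1,\dots,P_d\subseteq U$ called \emph{ports}.
\begin{itemize}
\item $K$ has \emph{strength} $\gamma$ if there is a polymatroid $g$ on $U$ that is at most $1$ on all singletons and all members of $\cE$, such that $g(\bigcup_{i\in J}P_i)\ge\gamma\sqrt{|J|}$ for all $J\subseteq[d]$.
\item $K$ has \emph{cost} $\sigma$ if $\sum_{i\in[d]}h(P_i)\le d\sigma\cdot\max_{E\in\cE}h(E)$ for all entropic $h$ on $U$.
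\end{itemize}
\end{definition}

\begin{example}\label{exa:simple}
Let $d\ge2$, $U=[d]$, $\cE=\{U\}$ and $P_i=\{i\}$. This gadget has cost $1$. The polymatroid $g(A)=\min(1,|A|)$ shows that it has strength $1/\sqrt d$.
\end{example}

We connect copies of a gadget along the edges of a hypercube.

\begin{definition}[Cube network]
Let $K$ be a gadget with $d$ ports, and put $n:=2^d$. The hypergraph $H_K$ has vertex set $\{0,1\}^d\times U$ and the following edges:
\begin{itemize}
\item the set $\{x\}\times E$ for every $x\in\{0,1\}^d$ and non-empty $E\in\cE$;
\item all two-element subsets of $\{x\}\times U$ for every $x\in\{0,1\}^d$;
\item all pairs $\{(x,u),(x',u')\}$ where $x$ and $x'$ differ exactly in coordinate $i$ and $u,u'\in P_i$.
\end{itemize}
\end{definition}

We will see that $\subw(H_K)$ is at least of order $\gamma n$, while $H_K$-instances can be compiled with an exponent of order $\sigma n+|U|$. We can now state our main theorems. The first part of Theorem~\ref{thm:main} is witnessed by cube networks.

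\begin{theorem}\label{thm:main}
\leavevmode
\begin{enumerate}
\item\label{main:upper} For every $\varepsilon>0$ there are a hypergraph $H$ and an algorithm that computes a deterministic DNNF for any $N$-bounded $H$-instance in time $O(N^{\varepsilon\cdot\subw(H)})$.
\item\label{main:lower} There is an absolute constant $c>0$ with the following property. For every hypergraph $H$ with $k=\subw(H)$ and all sufficiently large $N$, there is an $N$-bounded $H$-instance for which every DNNF has size at least $N^{ck/\sqrt{\log(1+k)}}$.
\end{enumerate}
\end{theorem}

The second theorem describes the relation between the two width measures.

\begin{theorem}\label{thm:adw}
There are absolute constants $C,c>0$ such that the following hold, where $a=\adw(H)$.
\begin{enumerate}
\item Every hypergraph $H$ satisfies $\subw(H)\le Ca\sqrt{\log(1+a)}$.
\item There are hypergraphs $H$ with arbitrarily large $a$ and $\subw(H)\ge ca\sqrt{\log(1+a)}$.
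\end{enumerate}
\end{theorem}

\section{Properties of Gadgets}\label{sct:properties}

Most of this section is devoted to showing that strength can exceed cost by any factor.

\begin{proposition}\label{prop:gap}
For every $t\ge1$ there is a gadget with $|U|<2^d$, cost $\sigma\ge1$ and strength $\gamma\ge\frac14\left(\frac{34}{33}\right)^t\sigma$.
\end{proposition}

\subsection{A Small Gap}

It is convenient to work with an intermediate notion first. In the following, lists may contain repetitions, and $\avg$ denotes the uniform average over a list.

\begin{definition}[System]
A \emph{system of type $(\alpha,\zeta,\theta)$} consists of a polymatroid $g$ on a set $U$ that is at most $1$ on singletons, and of two non-empty lists $\cE$ and $\cZ$ of subsets of $U$, such that
\begin{itemize}
\item[(S1)] $g(E)\le\alpha$ for all $E\in\cE$,
\item[(S2)] $g(Z)=|Z|=\zeta$ for all $Z\in\cZ$, and
\item[(S3)] $\avg_{Z\in\cZ}h(Z)\le\theta\cdot\avg_{E\in\cE}h(E)$ for all entropic $h$ on $U$.
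\end{itemize}
\end{definition}

By submodularity, (S2) implies $g(Z')=|Z'|$ for all $Z'\subseteq Z$. If $g$ is entropic, then $\zeta\le\alpha\theta$. We are interested in systems that violate this inequality.

\begin{lemma}\label{lem:base}
There is a system $(U_0,g_0,\cE_0,\cZ_0)$ of type $(3,4,22/17)$ with $|\cE_0|=22$ and $|\cZ_0|=17$, in which $|E|=4$ and $g_0(E)=3$ for all $E\in\cE_0$.
\end{lemma}
\begin{proof}
The V\'amos matroid~\cite{Oxley11} has rank $4$ and eight points, which are grouped into pairs $a,b,c,d$. We write unions by juxtaposition. The sets $ac,ad,bc,bd,cd$ have rank $3$, and all other sets of four points are bases. Zhang and Yeung~\cite{ZY98} proved that any four random variables satisfy
\[
2I(c;d)\le I(a;b)+I(a;cd)+3I(c;d\mid a)+I(c;d\mid b).
\]
Expanding the mutual informations, we get for every entropic $h$
\begin{multline}\label{eq:zy}
h(a)+2h(c)+2h(d)+h(ab)+4h(acd)+h(bcd)\\ \le 3h(cd)+3h(ac)+3h(ad)+h(bc)+h(bd).
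\end{multline}
Let $g_0$ be the rank function of the direct sum of two V\'amos matroids, the second with pairs $a',b',c',d'$. Add the two corresponding copies of~\eqref{eq:zy}. The right side consists of $22$ sets of rank $3$, counted with multiplicity, and these form $\cE_0$.

On the left side, use $h(a)+h(a')\ge h(aa')$, and do the same for $c$ and $d$. Also replace each of $acd$, $bcd$, $a'c'd'$ and $b'c'd'$ by four independent points in it. Neither step increases the left side. What remains are $5+2\cdot6=17$ independent sets of size $4$, and these form $\cZ_0$.
\end{proof}

\subsection{Amplifying the Gap}

The next lemma lets the sets $Z$ of one system serve as the sets $E$ of the base system. The entropy inequalities then compose. We arrange the copies along a graph of large girth, so that the polymatroids can be combined as well.

\begin{lemma}\label{lem:amplify}
If there is a system of type $(\alpha,\zeta,\theta)$, then there is a system of type $(3\alpha+1,\,4\zeta,\,\frac{22}{17}\theta)$.
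\end{lemma}
\begin{proof}
Let $(U,g,\cE,\cZ)$ be the given system and let $q:=|\cZ|$. We set
\[
\varepsilon:=\frac1{|U|+4q\zeta},\qquad \kappa:=4\zeta(1+\varepsilon),\qquad L:=\lceil\kappa/\varepsilon\rceil .
\]
Choose a finite simple bipartite graph $G$ of girth greater than $2qL$ in which all left nodes have degree $q$ and all right nodes have degree $22$. Such graphs exist for all degrees and girths~\cite{FLSUW95}.

Every left node $x$ receives a copy $U_x$ of $U$, and its edges are labeled bijectively with the entries of $\cZ$. Every right node $y$ receives $\zeta$ copies $V_{y,1},\dots,V_{y,\zeta}$ of $U_0$, and its edges are labeled bijectively with the entries of $\cE_0$. We use $g$ and $g_0$ also on these copies. Let $U'$ be the disjoint union of all $V_{y,s}$, and let $\Omega$ be the disjoint union of $U'$ and all $U_x$.

An edge $f=xy$ now has two labels. The first determines a set $Z_f=\{z_{f,1},\dots,z_{f,\zeta}\}\subseteq U_x$. The second determines a set $E_{f,s}\subseteq V_{y,s}$ for each $s\in[\zeta]$. We think of $z_{f,s}$ as standing for $E_{f,s}$. For $T\subseteq\Omega$ define
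\begin{align*}
T_{y,s}&:=(T\cap V_{y,s})\cup\bigcup\{E_{f,s}\mid y\in f,\ z_{f,s}\in T\},\\
\varphi_x(T)&:=3g(T\cap U_x),\qquad\qquad \varphi_y(T):=\sum_{s\in[\zeta]}g_0(T_{y,s}),\\
\varphi(T)&:=\sum_x\varphi_x(T)+\sum_y\varphi_y(T)-3\sum_f|T\cap Z_f|.
\end{align*}
The map $T\mapsto T_{y,s}$ preserves unions, so $\varphi_y$ is submodular. The subtracted term is additive in $T$. Hence $\varphi$ is submodular, and so is $\psi(T):=\varphi(T)+\varepsilon|T|$.

\begin{claim}\label{clm:forest}
If $|T|\le2L$, then $\varphi(T)\ge\varphi_{y}(T)\ge0$ for every right node $y$.
\end{claim}
\begin{proof}
Both endpoints $v$ of an edge $f$ satisfy $\varphi_v(T)\ge3|T\cap Z_f|$. For the left endpoint this follows from (S2). For the right endpoint, every $z_{f,s}\in T$ contributes a set of rank $3$ to a different summand.

At most $q|T|\le2qL$ edges have $T\cap Z_f\ne\emptyset$, so these edges form a forest. Root its trees, using $y$ as a root if it occurs, and charge every edge to its endpoint farther from the root. Every node is charged at most once, and $y$ is not charged.
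\end{proof}

For $A\subseteq U'$ let
\[
\hat g(A):=\min\bigl(\{\kappa\}\cup\{\psi(T)\mid A\subseteq T\subseteq\Omega,\ |T|\le L\}\bigr).
\]

\begin{claim}
The function $\hat g$ is a polymatroid.
\end{claim}
\begin{proof}
It is monotone by definition, and $\hat g(\emptyset)=0$ by Claim~\ref{clm:forest}. If $\hat g(A)=\kappa$ or $\hat g(B)=\kappa$, then the submodular inequality for $A$ and $B$ follows from monotonicity. Otherwise, let $T_A$ and $T_B$ attain the two minima. Then $\psi(T_A\cap T_B)\ge\hat g(A\cap B)$.

We also have $\psi(T_A\cup T_B)\ge\hat g(A\cup B)$. If $|T_A\cup T_B|\le L$, this holds by definition. If not, then Claim~\ref{clm:forest} gives $\psi(T_A\cup T_B)\ge\varepsilon L\ge\kappa$. It remains to apply the submodularity of $\psi$ to $T_A$ and $T_B$.
\end{proof}

The new system has ground set $U'$ and polymatroid $g':=\hat g/(1+\varepsilon)$. Taking $T=\{v\}$ shows that $g'$ is at most $1$ on singletons. For $u\in U_x$ let $u^*:=\bigcup\{E_{f,s}\mid z_{f,s}=u\}$, and for $A\subseteq U_x$ let $A^*:=\bigcup_{u\in A}u^*$. The two lists are as follows.
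\begin{itemize}
\item For every left node $x$ and every $E\in\cE$, the list $\cE'$ contains $E_x^*$, where $E_x$ is the copy of $E$ in $U_x$.
\item For every right node $y$ and every $Z\in\cZ_0$, the list $\cZ'$ contains the union $Z^y$ of the copies of $Z$ in $V_{y,1},\dots,V_{y,\zeta}$.
\end{itemize}

For (S1), take $T:=E_x\cup E_x^*$, so that $|T|\le1/\varepsilon\le L$. Consider an edge $f=xy$. Since $G$ is simple, $T_{y,s}$ equals $E_{f,s}$ if $z_{f,s}\in T$ and is empty otherwise. Thus $\varphi_y(T)=3|T\cap Z_f|$. All terms of $\varphi(T)$ other than $\varphi_x(T)$ therefore cancel or vanish, and $g'(E_x^*)\le\psi(T)\le3\alpha+1$.

For (S2), note that $|Z^y|=4\zeta$. If $Z^y\subseteq T$ and $|T|\le L$, then Claim~\ref{clm:forest} gives $\psi(T)\ge\varphi_y(T)+4\zeta\varepsilon\ge\kappa$. Hence $g'(Z^y)=4\zeta$.

For (S3), let $h$ be entropic on $U'$, and put $E_f:=\bigcup_sE_{f,s}$. At a right node $y$, group the $\zeta$ copies of each point of $U_0$ into one variable. At a left node $x$, regard each $u^*$ as one variable. Then (S3) for the base system and for the given system yields
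\[
\avg_{Z\in\cZ_0}h(Z^y)\le\tfrac{22}{17}\avg_{f\ni y}h(E_f),\qquad
\avg_{f\ni x}h(Z_f^*)\le\theta\avg_{E\in\cE}h(E_x^*).
\]
Average the first inequality over $y$ and the second over $x$. Since both sides of $G$ are regular, the two averages over $f$ become the uniform average over all edges. As $E_f\subseteq Z_f^*$, we can chain the two inequalities and obtain (S3).
\end{proof}

\subsection{From Systems to Gadgets}

In a system, a union of many sets $Z$ need not have a large value. We repair this by spreading every port over many independent copies.

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
Starting from Lemma~\ref{lem:base}, apply Lemma~\ref{lem:amplify} $t-1$ times. This gives a system $(U_1,g_1,\cE_1,\cZ_1)$ of type $(\alpha,4^t,\theta)$ with $3\le\alpha\le2\cdot3^t$ and $\theta=(22/17)^t$. Write $\cZ_1=(Z_1,\dots,Z_q)$, where $q\ge2$. Choose an integer $w\ge2q$ with $2^w>w^q|U_1|$.

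The gadget has ground set $U:=[w]^q\times U_1$, and $\cE$ consists of the sets $\{p\}\times E$ with $p\in[w]^q$ and $E\in\cE_1$. For every axis-parallel line $\ell$ of the grid $[w]^q$, say in direction $i$, there is a port $\ell\times Z_i$. Thus $d=qw^{q-1}\ge w$ and $|U|<2^d$.

For entropic $h$, subadditivity and (S3) bound the sum of $h$ over all ports by
\[
\sum_{p\in[w]^q}\sum_{i\in[q]}h(\{p\}\times Z_i)\le w^qq\theta\max_{E\in\cE}h(E).
\]
So the gadget has cost $\sigma:=w\theta\ge1$.

For the strength, let $g$ be the direct sum of the copies of $g_1/\alpha$. We claim that any $j$ lines cover at least $w\sqrt j/2$ grid points. Two lines share at most one point, so for $j\le w$ they cover at least $jw/2$ points. Every point lies on $q$ lines, so for $j>w$ they cover at least $\max(w^2/2,\,jw/q)\ge w\sqrt{wj/(2q)}\ge w\sqrt j$ points.

Every covered point contributes at least $4^t/\alpha$ to the value of $g$ on the union of the $j$ ports. So the gadget has strength $\gamma:=w4^t/(2\alpha)$, and $\gamma/\sigma\ge\frac14\left(\frac43\cdot\frac{17}{22}\right)^t=\frac14\left(\frac{34}{33}\right)^t$.
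\end{proof}

\subsection{The Width of Cube Networks}

The square root in the definition of strength matches an isoperimetric inequality of Talagrand~\cite{Talagrand93}. We need its robust form, due to Khot, Minzer and Safra~\cite{KMS18}, and include a proof by the usual interpolation argument.

\begin{lemma}\label{lem:iso}
Let $A\subseteq\{0,1\}^d$ with $n/3\le|A|\le2n/3$. Assign every cube edge between $A$ and its complement to one of its endpoints, and let $j_x$ be the number of edges assigned to $x$. Then $\sum_x\sqrt{j_x}\ge n/4$.
\end{lemma}
\begin{proof}
Identify the cube with $\{-1,1\}^d$. Let $F$ be the multilinear polynomial that is $1$ on $A$ and $-1$ on the rest of the cube. Its variance on the cube is at least $8/9$. Expanding $F$ into monomials shows that this variance equals
\[
\int_0^1\frac1n\sum_x\sum_{i\in[d]}\partial_iF(x)\,\partial_iF(rx)\,dr.
\]
Fix $x$ and $r<1$, and let $y\in\{-1,1\}^d$ have independent coordinates with means $rx_i$. The functions $(y_i-rx_i)/\sqrt{1-r^2}$ are orthonormal, and their inner products with $F(y)$ are $\sqrt{1-r^2}\,\partial_iF(rx)$. By Bessel's inequality, $\sum_i\partial_iF(rx)^2\le1/(1-r^2)$.

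Now $|\partial_iF(x)|$ is $1$ if the edge at $x$ in direction $i$ is cut, and $0$ otherwise. Neither factor in the sum depends on $x_i$. So we may count every cut edge twice at the endpoint to which it is assigned. By Cauchy--Schwarz, the integrand is at most $\frac2n\sum_x\sqrt{j_x}/\sqrt{1-r^2}$. Integration gives $\frac89\le\frac\pi n\sum_x\sqrt{j_x}$, and $\frac8{9\pi}>\frac14$.
\end{proof}

\begin{lemma}\label{lem:width}
If $K$ has strength $\gamma$, then $\subw(H_K)\ge\gamma n/8$.
\end{lemma}
\begin{proof}
Let $g$ witness the strength, and put $b(S):=\frac12\sum_xg(\{u\mid(x,u)\in S\})$. This is an edge-dominated polymatroid for $H_K$.

Consider a tree decomposition. The vertices of $\{x\}\times U$ are pairwise adjacent, so they lie in the bag of some tree node $t_x$. Choose a tree node $\tau$ such that every component of the tree without $\tau$ contains $t_x$ for at most $n/2$ points $x$. Let $S$ be the bag of $\tau$. Group the points $x$ by these components, putting every $x$ with $t_x=\tau$ into a group of its own. Some union $A$ of groups satisfies $n/3\le|A|\le2n/3$.

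Let $x\in A$ and $x'\notin A$ differ exactly in coordinate $i$. We claim that $S$ contains $\{x\}\times P_i$ or $\{x'\}\times P_i$. Otherwise, there are $u,u'\in P_i$ with $(x,u),(x',u')\notin S$. The subtrees of these two vertices avoid $\tau$ and contain $t_x$ and $t_{x'}$, respectively. They intersect, because the two vertices are adjacent. So $x$ and $x'$ are in the same group, a contradiction.

Assign every cut edge to an endpoint whose port lies in $S$. Then Lemma~\ref{lem:iso} gives $b(S)\ge\frac12\sum_x\gamma\sqrt{j_x}\ge\gamma n/8$.
\end{proof}

\section{Algorithms}\label{sct:algorithms}

\subsection{Tree decompositions of cube networks}

If the ports are small on average, then the cube can be halved repeatedly along cheap directions. Which directions are cheap depends on the data.

\begin{lemma}\label{lem:decompose}
Give each port $\{x\}\times P_i$ a weight $a_{x,i}\ge0$, and suppose that $\sum_{i\in[d]}a_{x,i}\le ds$ for every $x$. Then one can compute a tree decomposition of $H_K$ in which every bag is a union of ports of total weight at most $3ns$ and of at most one set $\{x\}\times U$. Every set $\{x\}\times U$ is contained in a bag.
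\end{lemma}
\begin{proof}
We build a binary tree of subcubes, with the whole cube as its root. A subcube $Q$ of dimension $r\ge1$ has a free direction $i$ with $\sum_{x\in Q}a_{x,i}\le2^rds/r$. Split $Q$ in this direction, and let $S_Q:=Q\times P_i$. The bag of an inner node $Q$ is the union of $S_Q$ and of the sets $S_{Q'}$ for all its ancestors $Q'$. The bag of a leaf $x$ is the bag of its parent together with $\{x\}\times U$.

Edges inside $\{x\}\times U$ are covered by the leaf $x$. Edges between $x$ and a neighbor $x'$ are covered by the subcube at which $x$ and $x'$ are separated. A vertex $(x,u)$ can lie in $S_Q$ only if $x\in Q$. So it appears exactly in the subtree below the highest $Q$ with $(x,u)\in S_Q$, or only in the leaf $x$ if there is no such $Q$.

Finally, the ports in a bag have total weight at most $ds\sum_{r=1}^d2^r/r\le3ns$. Here we use $\sum_{r=1}^d2^r/r\le3\cdot2^d/d$, which is checked directly for $d\le3$ and then follows by induction.
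\end{proof}

\subsection{Construction of DNNFs}

To connect entropies with the sizes of projections, we split relations into blocks. For a non-empty $R\subseteq D^U$, let $h_R$ be the entropic polymatroid of the uniform distribution on $R$.

\begin{lemma}\label{lem:blocks}
Let $R\subseteq D^U$ with $|R|\le N^{|U|}$, and let $\Lambda:=(1+|U|\log N)^d$. In time $N^{|U|}(\log N)^{O(1)}$ one can partition $R$ into $(\log N)^{O(1)}$ blocks $B$ such that $\log|\pi_{P_i}B|\le h_B(P_i)+\log(2\Lambda)$ for all $i\in[d]$.
\end{lemma}
\begin{proof}
For a tuple of $R$ and $i\in[d]$, let $k_i$ be the integer such that at least $2^{k_i}$ and fewer than $2^{k_i+1}$ tuples of $R$ agree with it on $P_i$. There are at most $\Lambda$ vectors $(k_1,\dots,k_d)$. Let $B$ consist of the tuples with a most frequent vector. Then $|B|\ge|R|/\Lambda$ and $|\pi_{P_i}B|\le|R|/2^{k_i}$.

Under the uniform distribution on $B$, every value on $P_i$ has probability at most $2^{k_i+1}/|B|\le2\Lambda/|\pi_{P_i}B|$. This gives the claimed bound on the entropy. Remove $B$ and repeat with the remaining tuples. Each round removes at least a $1/\Lambda$ fraction, so there are $O(\Lambda\log N)$ rounds.
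\end{proof}

\begin{proposition}\label{prop:algorithm}
If $K$ has cost $\sigma$, then a deterministic DNNF for an $N$-bounded $H_K$-instance can be computed in time $O(N^{3n\sigma+|U|+1})$.
\end{proposition}
\begin{proof}
Every variable has at most $N$ possible values. So for each $x\in\{0,1\}^d$ we can list the relation $R_x$ of all assignments to $\{x\}\times U$ that satisfy the constraints inside this set. We partition every $R_x$ by Lemma~\ref{lem:blocks}. There are $(\log N)^{O(1)}$ ways to choose one block $B_x$ for every $x$, and every solution is consistent with exactly one choice. It therefore suffices to compile each choice separately and to join the results by a $\cup$-gate.

Fix a choice, and let $a_{x,i}:=\log|\pi_{P_i}B_x|$. The tuples of $B_x$ satisfy the constraints on the sets $\{x\}\times E$, so $h_{B_x}(E)\le\log N$ for all $E\in\cE$. Since $K$ has cost $\sigma$, we get
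\[
\sum_{i\in[d]}a_{x,i}\le d\bigl(\sigma\log N+\log(2\Lambda)\bigr).
\]
Apply Lemma~\ref{lem:decompose} to these weights. For each bag, list all assignments obtained by combining one tuple of $\pi_{P_i}B_x$ for each of its ports and, if the bag includes a set $\{x\}\times U$, one tuple of $B_x$. There are at most $(2\Lambda)^{3n}N^{3n\sigma+|U|}$ combinations. Keep those that agree on shared variables and satisfy all constraints inside the bag.

An assignment satisfies all the resulting bag relations if and only if it is a solution that is consistent with the chosen blocks. Lemma~\ref{lem:dp} now yields the circuit. All polylogarithmic factors together are $O(N)$.
\end{proof}

\begin{proof}[Proof of part~\ref{main:upper} of Theorem~\ref{thm:main}]
Let $K$ be the gadget of Proposition~\ref{prop:gap} for some $t$. Since $|U|+1\le n\le n\sigma$, the exponent in Proposition~\ref{prop:algorithm} is at most $4n\sigma$. By Lemma~\ref{lem:width},
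\[
4n\sigma\le16\left(\tfrac{33}{34}\right)^tn\gamma\le128\left(\tfrac{33}{34}\right)^t\subw(H_K).
\]
For large $t$, this is at most $\varepsilon\cdot\subw(H_K)$.
\end{proof}

\section{Lower Bounds}\label{sct:lower}

Let $m$ be a probability measure on the vertices of a hypergraph $H$. An \emph{$m$-balanced separation} is a partition $(X,S,Y)$ of $V$, possibly with empty parts, such that no edge meets both $X$ and $Y$ and $m(X),m(Y)\le2/3$. The lower bound of Theorem~\ref{thm:main} is based on the following statement.

\begin{proposition}\label{prop:heavy}
There are absolute constants $k_0,c>0$ such that the following holds whenever $\subw(H)\ge k_0$. There are a probability measure $m$ on $V$ with $m(v)\le2/3$ for all $v$ and a fractional independent set $\nu$ such that every $m$-balanced separation $(X,S,Y)$ satisfies
\[
\nu(S)\ge c\cdot\subw(H)/\sqrt{\log\subw(H)}.
\]
\end{proposition}

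\subsection{Lower Bound for separators}

We use two known results. For a weighting $w\colon E(H)\to\mathbb R_{\ge0}$ and a path $P$, let $w(P)$ be the total weight of the edges that meet $P$. We call $w$ a \emph{fractional $(A,B)$-separator} if $w(P)\ge1$ for every path $P$ from $A$ to $B$. Its weight is $\sum_ew(e)$.

\begin{theorem}[{Marx~\cite[Section~5]{Marx13}}]\label{thm:marx}
There is an absolute constant $\lambda>0$ such that every hypergraph $H$ of sufficiently large submodular width has a fractional independent set $\mu$ and a set $W\subseteq V$ with the following properties. We have $\mu(W)\ge\lambda\subw(H)$, and for all disjoint $A,B\subseteq W$, every fractional $(A,B)$-separator has weight at least $\lambda\min(\mu(A),\mu(B))$.
\end{theorem}

A \emph{cut metric} on a finite set is given by a random subset. The distance of two points is the probability that exactly one of them lies in the subset. Distinct points may have distance $0$. Up to a factor $4$, these distances are squared Euclidean distances of unit vectors, and they satisfy the triangle inequality. So the following is a special case of~\cite[Theorem~1]{ARV09}.

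\begin{theorem}[Arora, Rao and Vazirani]\label{thm:arv}
There is an absolute constant $\beta>0$ such that the following holds. If a cut metric on $p\ge2$ points has average distance at least $1/10$ over all ordered pairs, then there are two sets of at least $\beta p$ points each whose distance is at least $\beta/\sqrt{\log p}$.
\end{theorem}

\begin{proof}[Proof of Proposition~\ref{prop:heavy}]
Take $\mu$ and $W$ from Theorem~\ref{thm:marx}. Let $k:=\mu(W)$, which we may assume to be large, and let $m(A):=\mu(A\cap W)/k$. Then $m(v)\le1/k\le2/3$. Define
\[
\omega:=\max_\nu\min_{(X,S,Y)}\nu(S),
\]
where $\nu$ ranges over fractional independent sets and $(X,S,Y)$ over $m$-balanced separations. Put
\[
\delta:=\frac\beta{32\sqrt{\log k}}\le\frac1{200},\qquad \eta:=\min\Bigl(\frac1{100},\frac\lambda{100},\frac{\lambda\beta}2\Bigr).
\]
Since $k\ge\lambda\subw(H)$, it suffices to show $\omega\ge\eta\delta k$. Assume for contradiction that $\omega<\eta\delta k$.

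By the minimax theorem, there is a random $m$-balanced separation $(X,S,Y)$ such that $\mathbb E[\nu(S)]\le\omega$ for all fractional independent sets $\nu$. By linear programming duality, there is then an edge weighting $w$ of total weight at most $\omega$ with
\[
\Pr[v\in S]\le\len(v):=\sum_{e\ni v}w(e)\qquad\text{for all }v\in V.
\]
We extend $\len$ additively to vertex sets. Let $\dist$ be the cut metric given by the random set $Y$. If a connected set avoids $S$, then it lies inside $X$ or inside $Y$. Moreover, an edge meets an induced path in at most two vertices. Hence
\begin{align}
\dist(u,v)&\le\len(P)&&\text{for every connected set $P$ containing $u$ and $v$,}\label{eq:dist}\\
\len(P)&\le2w(P)&&\text{for every induced path $P$.}\label{eq:len}
\end{align}

Since $\mu$ is a fractional independent set, we have $\sum_vm(v)\len(v)\le\omega/k$. This has two consequences. First, the set $F:=\{v\mid\len(v)\ge\delta\}$ satisfies $m(F)\le\omega/(\delta k)<1/100$. Second, $\mathbb E[m(S)]\le\omega/k\le1/30$. As $1/3-m(S)\le m(Y)\le2/3$, it follows for independent $u,v\sim m$ that
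\begin{equation}\label{eq:spread}
\mathbb E[\dist(u,v)]=\mathbb E\bigl[2m(Y)(1-m(Y))\bigr]\ge\tfrac23\bigl(\tfrac13-\tfrac1{30}\bigr)=\tfrac15 .
\end{equation}

The number of vertices is not bounded in terms of $k$, so we have to cluster them before we can apply Theorem~\ref{thm:arv}. Call a component of $H-F$ \emph{small} if its diameter under $\dist$ is at most $2\delta$.

\begin{claim}\label{clm:centers}
There are $M\le2\omega/\delta$ vertices, called centers, such that every vertex in a component of $H-F$ that is not small has distance at most $4\delta$ from a center.
\end{claim}
\begin{proof}
Choose a maximal family of induced paths $P$ in $H-F$ with $\delta\le\len(P)<2\delta$ such that no edge meets two of them. By~\eqref{eq:len}, the family has at most $2\omega/\delta$ members. Pick one center on each path.

Let $v$ lie in a component that is not small. Then some vertex of this component has distance more than $\delta$ from $v$. By~\eqref{eq:dist}, an induced path in $H-F$ that starts at $v$ has length at least $\delta$. Its shortest prefix of length at least $\delta$ has length less than $2\delta$. By maximality, some edge meets both this prefix and a path of the family. Their union is connected, and~\eqref{eq:dist} gives the claim.
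\end{proof}

In each of the two following cases, we find disjoint sets $A,B\subseteq W$ of measure at least $\eta/\lambda$ for which $w/\delta$ is a fractional $(A,B)$-separator. Theorem~\ref{thm:marx} then gives $\omega/\delta\ge\eta k$, which is the desired contradiction.

\paragraph*{Case 1 (the small components have total measure at least $1/100$):}
By~\eqref{eq:spread}, no small component has measure more than $19/20$. So some union $A'$ of small components has measure between $1/100$ and $19/20$. Let $A:=A'\cap W$ and $B:=W\setminus(A'\cup F)$. Both sets have measure at least $1/100$. Every path $P$ between them meets $F$ and thus satisfies $w(P)\ge\delta$.

\paragraph*{Case 2 (the small components have total measure less than $1/100$):}
Assign every vertex covered by Claim~\ref{clm:centers} to a center within distance $4\delta$. These vertices have total measure at least $98/100$. If a center receives measure $r$, make $\lfloor100Mr\rfloor$ copies of it. We obtain $p$ points, where $97M\le p\le100M$. Unassigned vertices and rounding discard measure at most $3/100$. So by~\eqref{eq:spread}, the points have average distance at least $\frac15-8\delta-\frac6{100}\ge\frac1{10}$.

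We have $p\le200\omega/\delta\le2k\le k^2$. Theorem~\ref{thm:arv} therefore gives two sets of at least $\beta p$ points at distance at least $16\delta$. Let $A$ and $B$ consist of the vertices of $W$ that are assigned to the centers occurring in the first and in the second set, respectively. They are disjoint, have measure at least $\beta p/(100M)\ge\beta/2$, and are at distance at least $8\delta$. Every path $P$ from $A$ to $B$ contains an induced path with the same endpoints. By~\eqref{eq:dist} and~\eqref{eq:len}, we get $w(P)\ge4\delta\ge\delta$.
\end{proof}

\subsection{Lower Bound for DNNF}

We now place a constraint that is far from being a product on every pair of adjacent variables. A rectangle then has to take very few values on a whole separator. Random relations are used for this purpose in~\cite{BV26}.

\begin{lemma}\label{lem:lower}
Let $m$ be a probability measure on $V$ with $m(v)\le2/3$ for all $v$. Let $\nu$ be a fractional independent set with $\nu(S)\ge\omega$ for all $m$-balanced separations $(X,S,Y)$. Then for all large $N$ there is an $N$-bounded $H$-instance for which every DNNF has size $\Omega(N^\omega/(\log N)^{|V|})$.
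\end{lemma}
\begin{proof}
Give every vertex $v$ a set $D_v$ of $\lfloor N^{\nu(v)}\rfloor$ values. For each of the $p$ pairs of adjacent vertices $u,v$, choose independently a uniformly random subset $G_{uv}\subseteq D_u\times D_v$. Let $R_e$ consist of the tuples in $\prod_{v\in e}D_v$ that respect $G_{uv}$ for all distinct $u,v\in e$. The resulting instance $I$ is $N$-bounded, because $\nu(e)\le1$.

The expected fraction of solutions in $\prod_vD_v$ is $2^{-p}$. So this fraction is at least $2^{-p-1}$ with probability at least $2^{-p-1}$. Let $t:=\lceil3\log N\rceil$. The probability that some $G_{uv}$ contains a product of two sets of size $t$ is at most $pN^{2t}2^{-t^2}$, which tends to $0$. For large $N$, we can thus fix a choice that contains no such product and has $|\sol(I)|=\Omega(N^{\nu(V)})$.

Let $\mathfrak R\subseteq\sol(I)$ be a rectangle with respect to a partition $(X,Y)$ with $m(X),m(Y)\le2/3$. Let $S$ be the set of variables that take fewer than $t$ values in $\mathfrak R$. If $u\in X$ and $v\in Y$ are adjacent, then $\pi_{\{u\}}\mathfrak R\times\pi_{\{v\}}\mathfrak R\subseteq G_{uv}$, so $u$ or $v$ lies in $S$. Hence $(X\setminus S,S,Y\setminus S)$ is an $m$-balanced separation, and $|\mathfrak R|\le t^{|V|}N^{\nu(V)-\omega}$. The bound follows from Lemma~\ref{lem:rectangles}.
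\end{proof}

\begin{proof}[Proof of part~\ref{main:lower} of Theorem~\ref{thm:main}]
If $\subw(H)\ge k_0$, combine Proposition~\ref{prop:heavy} with Lemma~\ref{lem:lower}. Halving the constant absorbs the polylogarithmic factor. If $\subw(H)<k_0$, let one variable range over $N$ values and fix all others. Then every DNNF has at least $N$ input gates, which suffices for $c\le1/k_0$.
\end{proof}

\section{The Modular Case}\label{sct:modular}

In this section we compare submodular width with adaptive width. The upper bound comes from the separators of the previous section, and the simplest cube networks show that it cannot be improved.

\begin{proof}[Proof of Theorem~\ref{thm:adw}]
For the first part, let $k:=\subw(H)$. Since $a\ge1$, we may assume $k\ge k_0$. Take $m$ and $\nu$ from Proposition~\ref{prop:heavy}. Every tree decomposition has a bag $S$ such that all components of $H-S$ have measure at most $1/2$. These components can be grouped into two sets of measure at most $2/3$ each. So $S$ is the middle part of an $m$-balanced separation, and $a\ge ck/\sqrt{\log k}$ for the constant $c$ of the proposition. This implies $k=O(a^2)$, so $\log k=O(\log(1+a))$, and the claimed bound follows.

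For the second part, let $K$ be the gadget of Example~\ref{exa:simple}. Lemma~\ref{lem:width} gives $\subw(H_K)\ge2^d/(8\sqrt d)$. Let $\mu$ be a fractional independent set of $H_K$, and put $a_{x,i}:=\mu((x,i))$. Since $\{x\}\times U$ is an edge, we have $\sum_ia_{x,i}\le1$. Lemma~\ref{lem:decompose} with $s=1/d$ shows that
\[
a=\adw(H_K)\le3\cdot2^d/d+1\le4\cdot2^d/d.
\]
Thus $\subw(H_K)\ge a\sqrt d/32$ and $\log(1+a)=O(d)$. By the first part, $a$ tends to infinity with $d$.
\end{proof}

\section{Conclusion}\label{sct:conclusion}

For unbounded arity, submodular width does not determine the exponent of DNNF size up to a constant factor. The obstacle is that some polymatroids are very far from all entropy functions, and an algorithm can exploit this. Still, a hypergraph of submodular width $k$ never allows an exponent below $\Omega(k/\sqrt{\log k})$.

We have not determined how fast the largest possible saving grows. It is unbounded and at most $O(\sqrt{\log k})$, but our construction gives only very slow growth. By Theorem~\ref{thm:adw}, the upper bound cannot be improved by an argument that uses only fractional independent sets. Is there a combinatorial width measure that captures the exponent up to a constant factor? How far from entropic can a polymatroid on a given number of elements be? Finally, our lower bounds concern circuits, and we have not addressed conditional lower bounds for deciding satisfiability.

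\begin{thebibliography}{99}

\bibitem{AHS25} M.~Abo Khamis, X.~Hu, and D.~Suciu. Fast matrix multiplication meets the submodular width. \emph{Proc. ACM Manag. Data}, 3(2), 2025.

\bibitem{ANS17} M.~Abo Khamis, H.~Q. Ngo, and D.~Suciu. What do Shannon-type inequalities, submodular width, and disjunctive Datalog have to do with one another? In \emph{PODS}, 2017.

\bibitem{ARV09} S.~Arora, S.~Rao, and U.~Vazirani. Expander flows, geometric embeddings and graph partitioning. \emph{J. ACM}, 56(2), 2009.

\bibitem{BH18} M.-F. Balcan and N.~J.~A. Harvey. Submodular functions: Learnability, structure, and optimization. \emph{SIAM J. Comput.}, 47(3), 2018.

\bibitem{BMW24} C.~Berkholz, S.~Mengel, and H.~Wilhelm. A characterization of efficiently compilable constraint languages. In \emph{STACS}, 2024.

\bibitem{BS19} C.~Berkholz and N.~Schweikardt. Constant delay enumeration with FPT-preprocessing for conjunctive queries of bounded submodular width. In \emph{MFCS}, 2019.

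\bibitem{BV26} C.~Berkholz and H.~Vinall-Smeeth. Factorised representations of join queries: Tight bounds and a new dichotomy. In \emph{ICDT}, 2026.

\bibitem{BKL11} A.~Blasiak, R.~Kleinberg, and E.~Lubetzky. Lexicographic products and the power of non-linear network coding. In \emph{FOCS}, 2011.

\bibitem{BCMS16} S.~Bova, F.~Capelli, S.~Mengel, and F.~Slivovsky. Knowledge compilation meets communication complexity. In \emph{IJCAI}, 2016.

\bibitem{Darwiche01} A.~Darwiche. Decomposable negation normal form. \emph{J. ACM}, 48(4), 2001.

\bibitem{FKZ24} A.~Z. Fan, P.~Koutris, and H.~Zhao. Tight bounds of circuits for sum-product queries. \emph{Proc. ACM Manag. Data}, 2(2), 2024.

\bibitem{FHL08} U.~Feige, M.~Hajiaghayi, and J.~R. Lee. Improved approximation algorithms for minimum weight vertex separators. \emph{SIAM J. Comput.}, 38(2), 2008.

\bibitem{FLSUW95} Z.~F\"uredi, F.~Lazebnik, \'A.~Seress, V.~A. Ustimenko, and A.~J. Woldar. Graphs of prescribed girth and bi-degree. \emph{J. Combin. Theory Ser. B}, 64(2), 1995.

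\bibitem{Hrushovski93} E.~Hrushovski. A new strongly minimal set. \emph{Ann. Pure Appl. Logic}, 62(2), 1993.

\bibitem{KMS18} S.~Khot, D.~Minzer, and M.~Safra. On monotonicity testing and Boolean isoperimetric-type theorems. \emph{SIAM J. Comput.}, 47(6), 2018.

\bibitem{KLSSX24} V.~Korchemna, D.~Lokshtanov, S.~Saurabh, V.~Surianarayanan, and J.~Xue. Efficient approximation of fractional hypertree width. In \emph{FOCS}, 2024.

\bibitem{Marx13} D.~Marx. Tractable hypergraph properties for constraint satisfaction and conjunctive queries. \emph{J. ACM}, 60(6), 2013.

\bibitem{OZ15} D.~Olteanu and J.~Z\'avodn\'y. Size bounds for factorised representations of query results. \emph{ACM Trans. Database Syst.}, 40(1), 2015.

\bibitem{Oxley11} J.~Oxley. \emph{Matroid Theory}. Oxford University Press, second edition, 2011.

\bibitem{Talagrand93} M.~Talagrand. Isoperimetry, logarithmic Sobolev inequalities on the discrete cube, and Margulis' graph connectivity theorem. \emph{Geom. Funct. Anal.}, 3(3), 1993.

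\bibitem{ZY98} Z.~Zhang and R.~W. Yeung. On characterization of entropy function via information inequalities. \emph{IEEE Trans. Inform. Theory}, 44(4), 1998.

\end{thebibliography}
\end{document}
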